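\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}
\usepackage{microtype}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{xcolor}
\usepackage[colorlinks,allcolors=blue!55!black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\tilt}{tilt}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\D}{\mathcal D}
\numberwithin{equation}{section}
\title{A square-root bound in the sum-free subset problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct sets of $n$ positive integers with no sum-free subset
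larger than $n/3+n^{1/2+o(1)}$. The best exponent announced before
was $5/8$. Our set is a disjoint union of about $\sqrt n$ nearly
complete arithmetic progressions. A linearity test made of Schur
triples forces a large sum-free subset to follow one rotation on
almost all of them. Highly divisible common differences pay for what
this rotation gains near rational frequencies.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Call a set of integers \emph{sum-free} when the equation $x+y=z$
cannot be solved in it, even with $x=y$. Write $\alpha(A)$ for the
maximum size of a sum-free subset of $A$, and $f(n)$ for the least
value of $\alpha(A)$ over sets of $n$ positive integers. Erd\H{o}s
\cite{erdos} showed that $f(n)\ge n/3$ by keeping those $a\in A$ for
which $a\theta$ falls in the middle third of the circle, with
$\theta$ random. The size of the excess $f(n)-n/3$ is Problem~792
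in \cite{bloom}.

The excess is $o(n)$ by a theorem of Eberhard, Green and Manners
\cite{egm}, for which Eberhard \cite{eberhard} found a second proof.
It is $\gg\log\log n$ by a theorem of Bedert \cite{bedert}. Zhang
\cite[Theorem~1.1]{zhang} obtained the upper bound $O(n/\log n)$.
Han and Zhong \cite{hz} then proved that
\[
 n^{1/10000}\le f(n)-n/3\ll n^{64/65}
\]
for large $n$. They also report a longer manuscript in which the two
exponents become $1/117$ and $5/8$ \cite[Remark~1.2]{hz}. We lower
the upper exponent to $1/2$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for every $n\ge2$ some
set $A$ of $n$ positive integers satisfies
\[
 \alpha(A)\le\frac n3+\sqrt n\,\exp\big(C(\log n)^{6/7}\big).
\]
\end{theorem}

We do not prove a matching lower bound, and we do not know whether
$1/2$ is the true exponent. Unlike the sets in \cite{zhang,hz}, ours
do not lie in an interval of polynomial length. The proof uses
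compactness and does not compute $C$.

\subsection*{Outline of the proof}
The constructions in \cite{egm,zhang,hz} sample a weighted interval,
and the sample must be dense enough to inherit the Schur triples of
the interval. We keep their principle, due to Eberhard, Green and
Manners, that a gain at a rational frequency is paid for by small
multiples of its denominator. But we sample only the common
differences of progressions. There are about $L$ progressions, of
length at most $L$. A typical one gains $L^{o(1)}$ and a few may gain
$L$, so the total error is about $L$.

Section~\ref{sec:line} proves a linear stability estimate on one
progression. The one recent result we use is a structure theorem of
Han and Zhong, quoted as Proposition~\ref{prop:hz}.
Section~\ref{sec:bundle} groups the progressions into bundles on which
no sum-free set gains more than a small proportion.
Section~\ref{sec:multipliers} chooses dilates of these bundles so
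that, for each single frequency, the losses outweigh the gains.
Section~\ref{sec:tests} shows that the dilates do share a frequency,
by a test in the spirit of Blum, Luby and Rubinfeld \cite{blr}. The
test is weak, but failing it still costs more than a bundle can gain.
Section~\ref{sec:proof} adds up the estimates.

\section{From a product set to finite witnesses}\label{sec:witnesses}

Let $[n]=\{1,\dots,\lfloor n\rfloor\}$, $\T=\R/\Z$ and
$I=[1/3,2/3]\subset\T$. We write $\|\cdot\|$ for the distance to $\Z$,
and $\|\beta\pm\gamma\|$ for the smaller of $\|\beta+\gamma\|$ and
$\|\beta-\gamma\|$. This is a metric on $\T$ modulo sign. The number
of prime factors of $r$, with multiplicity, is $\Omega(r)$.

Let $L$ be a large power of two and $\lambda=\log L$. Implied
constants are absolute, and $o(1)$ refers to $L\to\infty$. Fix a prime
$K\in[\lambda,2\lambda]$ and put
\begin{gather*}
 h=\lceil\log\lambda\rceil,\qquad y=\lceil\exp(\lambda^{1/4})\rceil,
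 \qquad\eta=\exp(-\lambda^{1/3}),\\
 P=\exp(\lambda^{5/6}),\qquad X=\exp(\lambda^{6/7}).
\end{gather*}
In the list $h,K,y,1/\eta,P,X,L$, each term eventually exceeds any
fixed power of the one before.

\subsection{The block}
Put $Q=\lceil\eta^{-2}\rceil$ and $T=h\lceil\lambda^{1/3}\rceil$.
Consider the tree whose nodes of depth $t\le T$ are the sequences
$(k_1,\dots,k_t)\in[Q]^t$. Give each node of depth $t$ a set of
\[
 n_t=(h-1)^t(hQ)^{T-t}
\]
primes in $[P_t,3P_t/2]$, where $P_t=PQ^{-3t}\ge\sqrt P$. These primes
are its \emph{tags}, and no prime is used twice. Let $E$ be the set of
products $k_1\cdots k_tp$ with $p$ a tag of $(k_1,\dots,k_t)$.
Depth $t$ contributes $(1-1/h)^tn_0$ elements. Hence the tags of the
root make up at least a proportion $1/h$ of $E$, and
$\log|E|\ll h\lambda^{2/3}$. In particular there are enough primes.

Let $Y$ consist of the positive integers divisible neither by $K$ nor
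by a tag. The reciprocals of the tags sum to at most $\eta^3$, so
$|[n]\setminus Y|\le2n/K$ for all $n$. Put $\ell_v=2^{-v}L$ for
$0\le v\le V$, where $X\le\ell_V<2X$. We call $v$ a \emph{scale}.
The block is
\[
 B=\{K^vem:\ 0\le v\le V,\ e\in E,\ m\in Y\cap[\ell_v]\}.
\]
An element of $B$ determines its tag, hence $e$, and then $v$ and $m$.
Thus $L\le|B|\le LX$.

\subsection{The product set}

\begin{proposition}\label{prop:main}
There is a set $\D$ of positive integers with $L\le|\D|\le LX^{O(1)}$
such that the dilates $dB$, $d\in\D$, are disjoint and their union
$A_L$ satisfies
\[
 \alpha(A_L)\le|A_L|/3+LX^{O(1)}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming
Proposition~\ref{prop:main}]
We have $L^2\le|A_L|\le L^2X^{C'}$ for some constant $C'$. Given a
large $n$, take the largest $L$ with $L^2X^{C'}\le n$. Division of $n$
by $|A_L|$ leaves a quotient $O(X^{C'})$ and a remainder at most
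$n/2$. Repeat with the remainder until it is bounded. Take disjoint
dilates of the sets $A_L$ so obtained, as many of each as its
quotient, and add $O(1)$ further elements. The function $\alpha$ is
invariant under dilation and subadditive on unions. The excess is
therefore at most
$O(1)+\sum_{i\ge0}\sqrt{n/2^i}\exp(O((\log n)^{6/7}))$.
\end{proof}

We call the elements of $\D$ \emph{multipliers}. A sum-free set
$\mathcal S\subseteq A_L$ splits into the \emph{lines}
\[
 S(d,v,e)=\{m\in Y\cap[\ell_v]:\ dK^vem\in\mathcal S\}.
\]
The lines with given $d$ and $v$ form the \emph{bundle} $(d,v)$.

\section{Sum-free subsets of one progression}\label{sec:line}

Here $\ell$ is one of the lengths $\ell_v$, and a line of length
$\ell$ is any sum-free subset of $Y\cap[\ell]$.

\subsection{Discrepancy and bounded relations}
Let $\disc_n(\gamma)$ be the supremum of
\[
 \big|\#\{m\in Z\cap F:m\gamma\in U\}-|Z\cap F|\,|U|\big|
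\]
over intervals $F\subseteq[n]$, arcs $U$ and $Z\in\{\Z,Y\}$. It is at
least one. We shall majorize it by
\begin{equation}\label{eq:psi}
 \Psi_\ell(\beta)=\sum_s\ \min_{i_0\in[\ell/s]}
 \Big(\frac{\ell}{si_0}+\sum_{1\le i<i_0}\frac1i
 \min\Big(\frac\ell s,\frac1{\eta\|is\beta\|}\Big)\Big).
\end{equation}
Here $s\le\ell$ runs over the squarefree products of tags and $K$,
including $s=1$. There are at most $|E|^{O(\lambda^{1/6})}\le X$ such
$s$, and $\sum_s1/s\le2$. So $\Psi_\ell\le2\ell$. Moving $\beta$ by at
most $L^{-2}$ changes $\Psi_\ell(\beta)$ by a factor at most two.

\begin{lemma}\label{lem:disc}
\leavevmode
\begin{enumerate}
\item[(i)] If $1\le q\le R$ and $\|q\gamma\|\le R/n$, then
$\disc_n(\gamma)\gg n/R^2$.
\item[(ii)] If $n\ge P$, $\epsilon\ge\eta^2$ and
$\disc_n(\gamma)\ge\epsilon n$, then
$\|q\gamma\|\ll1/(\epsilon n)$ for some $1\le q\ll1/\epsilon$.
\item[(iii)] $\disc_\ell(\gamma)\ll\Psi_\ell(\beta)
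+\eta\ell^2\|\gamma\pm\beta\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $j=\lfloor n/(4R^2)\rfloor$. The $j$ multiples of $q$ in
$[qj]$ have phases in an arc of length $1/(2R)$, whose expected count
is at most $j/2$.

(ii) We may ignore the multiples of tags. Then for $s=1$ or $s=K$ the
ordinary discrepancy of $s\gamma$ on a subinterval of $[n/s]$ is at
least $\epsilon n/3$. Dirichlet's theorem gives a reduced
approximation with denominator $q'\le\epsilon n/6$ and
$\|q's\gamma\|\le6/(\epsilon n)$. Any $q'$ consecutive phases have
discrepancy $O(1)$. Hence $\epsilon n/3\le q'+O(n/(sq'))$, and we take
$q=sq'$.

(iii) Put $u=\|\gamma\pm\beta\|$. By inclusion and exclusion it
suffices to bound the ordinary discrepancy of $s\gamma$ on
subintervals of $[\ell/s]$ and to sum over $s$. For any integer
$i_1\ge1$, the Erd\H{o}s--Tur\'an inequality
\cite[Chapter~1]{ten} bounds this discrepancy by a constant times
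\[
 \frac{\ell}{si_1}+\sum_{i<i_1}\frac1i
 \min\Big(\frac\ell s,\frac1{\|is\gamma\|}\Big).
\]
Take $i_1=\min(i_0,\lceil1/(\eta\ell u)\rceil)$, with $i_0$ optimal in
\eqref{eq:psi}. For $i<i_1$ we have $isu\le s/(\eta\ell)$, so each term
of the sum is at most twice the corresponding term in \eqref{eq:psi}.
The first term is at most $\ell/(si_0)+\eta\ell^2u/s$.
\end{proof}

\begin{lemma}\label{lem:relations}
There is a constant $C_0$ as follows. Let $n\ge C_0$, and suppose that
$u+j\gamma\in U$ for at most $n/C_0$ values $j\in[n]$, in one of the
three settings below. Then $\|k\cdot\gamma\|\le C_0/n$ for a nonzero
integer vector $k$ of the indicated kind with $|k|_1\le C_0$.
\begin{enumerate}
\item[(a)] $U=I^2$ and $u\in\T^2$ is arbitrary. Then $k_1k_2=0$ or
$|k|_1\le3$.
\item[(b)] $U=I\times(-1/4,1/4)$ and $u=0$. Then $k_2=0$ or
$|k_1|=|k_2|=1$.
\item[(c)] $U=I^3$ and $u=0$. Then $k_3=0$ or $|k|_1\in\{1,3\}$.
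\end{enumerate}
\end{lemma}

\begin{proof}
Take counterexamples with $C_0\to\infty$. Along a subsequence
$u\to u_0$, and for each $k$ the quantity $n\|k\cdot\gamma\|$ is
bounded or tends to infinity. The vectors for which it is bounded form
a group $\Lambda$ containing no vector of the indicated kind. In
particular no nonzero element has last coordinate zero, so $\Lambda$
is cyclic, generated by $k$, say.

The coset $u_0+\ker k$ meets the interior $U^\circ$. This is clear if
$k=0$ or $k\cdot U^\circ=\T$. The only other cases are $k_1=0$ in (b)
and $|k|_1=2$ in (c), where $(1/2,0)$ and $(1/2,1/2,1/2)$ serve.
Choose a real trigonometric polynomial $\varphi\le\ind_U$ with positive
mean on the coset. For fixed $\epsilon$, the average of
$\varphi(u+j\gamma)$ over $j\le\epsilon n$ differs from this mean by
$O_\varphi(\epsilon)+o(1)$. For small $\epsilon$ this contradicts the
hypothesis.
\end{proof}

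\subsection{Linear stability}
Call a nonempty line $S$ \emph{circular} if
$\max_\theta\min_{m\in S}\|m\theta\|>1/4$, and then let $\theta_S$ be a
maximizer. This choice of frequency comes from
\cite[Lemma~4.2]{hz}. We use the following case of
\cite[Proposition~4.1]{hz}.

\begin{proposition}[Han and Zhong]\label{prop:hz}
There are an integer $Q_0\ge1$ and $\rho_0>0$ such that the following
holds. If $S\subseteq[n]$ is sum-free, $|S|\ge(1/3-\rho_0)n$, and
$S\cap[\rho_0n]$ contains a multiple of $Q_0$, then some $\theta$ has
$\|m\theta\|>1/4$ for all $m\in S$.
\end{proposition}

The \emph{excess} of a line is $\ex(S)=|S|-|Y\cap[\ell]|/3$. Its
\emph{defect} is
\[
 \Delta(S)=\min\big(\ell,\
 |S\triangle\{m\in Y\cap[\ell]:m\theta_S\in I\}|
 +\disc_\ell(\theta_S)\big)
\]
if $S$ is circular, and $\Delta(S)=\ell$ otherwise. The next proof uses
reflections, as does \cite[Lemma~6.1]{zhang}.

\begin{lemma}\label{lem:stability}
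A circular line satisfies
$\ex(S)+\Delta(S)/401\le O(\disc_\ell(\theta_S))$.
\end{lemma}

\begin{proof}
Write $\theta=\theta_S$, $D=\disc_\ell(\theta)$ and
$\min_{m\in S}\|m\theta\|=1/3-\xi$. At most $2\xi_+\ell+O(D)$ elements
of $S$ have phase outside $I$, so
$\Delta(S)\le4\xi_+\ell-\ex(S)+O(D)$. It suffices to show, for $\xi>0$,
that
\begin{equation}\label{eq:depth}
 \ex(S)\le-\xi\ell/100+O(D).
\end{equation}
Give the elements of $S$ signs so that the resulting set
$S'\subseteq[-\ell,\ell]$ has phases in $[1/3-\xi,1/2]$. No three
elements of $S'$, repeated or not, sum to zero. The \emph{depth} of
$x\in S'$ is $1/3$ minus its phase. Depth $\xi$ occurs at some $x_+>0$
and at some $-x_-<0$, since otherwise a small change of $\theta$ would
raise the minimum.

For an interval $F\subseteq[-\ell,\ell]$ put
$g(F)=|S'\cap F|-|(\pm Y)\cap F|/6$. This is additive, and
$g([-\ell,\ell])=\ex(S)$. We suppress errors $o(\xi\ell)+O(D)$. If all
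depths in $F$ are at most $\xi'\ge0$, then $g(F)\le\xi'|F|$. If
$x\in S'$ has depth $\xi'\ge0$ and $F=-x-F$, then
\begin{equation}\label{eq:reflect}
 g(F)\le-\xi'|F|/2 .
\end{equation}
Indeed, $x'\mapsto-x-x'$ permutes the integers of $F$ with phase in
$[1/3-\xi,1/3+\xi+\xi']$, so at most half of them lie in $S'$. The
other points of $S'\cap F$ lie in $\pm Y$ and have phases in an arc of
length $1/6-\xi-\xi'$.

Suppose that both $[0.9\ell,\ell]$ and $[-\ell,-0.9\ell]$ contain
points of depth at least $\xi/2$, say $x$ and $-x'$. Applying
\eqref{eq:reflect} to $(-x,0)$ and $(0,x')$ gives
$\ex(S)\le-\xi\ell/4$. Otherwise, by symmetry, $[0.9\ell,\ell]$
contains no such point. Apply \eqref{eq:reflect} first to
$[-\ell,\ell-x_+]$, then to $[x_--\ell,\ell]$, and then to both
$(-x_+,0)$ and $(0,x_-)$. This bounds $\ex(S)/\xi$ by each of
\[
 \tfrac32x_+-\ell-\tfrac12\min(x_+,\ell/10),\qquad
 \tfrac32x_--\ell,\qquad 2\ell-\tfrac32(x_++x_-).
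\]
Use the first if $x_+\le\ell/10$. Otherwise their average is
$-\ell/60$. This proves \eqref{eq:depth}.
\end{proof}

We shall fix small absolute constants, first $\delta$ and then
$\tau,c\le\delta$. The \emph{surplus} of a line is
\[
 \sigma(S)=\big(\ex(S)+c\Delta(S)\big)_+\le\ell .
\]
For circular lines $\sigma(S)\ll\disc_\ell(\theta_S)$. A line with
$\sigma(S)>0$ has $|S|\ge(1/3-2c)\ell$. Call $S$ \emph{thin} if
$|S|\le\ell/4$. A thin line has $\sigma(S)=0$ and $\Delta(S)\gg\ell$.
Our task is to show that the total surplus is negligible beside the
total defect.

\begin{lemma}\label{lem:flat}
Given an integer $Q_2\ge1$ and $0<\rho_2\le1$, there is $\rho>0$ as
follows. Let $n\ge1/\rho$, and let $S\subseteq[n]$ be sum-free, with
$|S|\ge(1/3-\rho)n$ and with no multiple of $Q_2$ in $[\rho_2n]$. Then
$S$ has density at least $1/2+\rho$ on a progression in $[n]$ of length
at least $\rho n$.
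\end{lemma}

We prove this in Appendix~\ref{app:flat}.

\begin{lemma}\label{lem:dense}
There is an absolute $\rho>0$ such that, if
$\sigma(S)\ge\epsilon\ell$ with $\epsilon\ge\eta$, then $S$ has density
at least $1/2+\rho$ on a progression in $[\ell]$ of difference
$O(1/\epsilon)$ and length at least $\eta^2\ell$.
\end{lemma}

\begin{proof}
Suppose that $S$ is not circular, or that
$\disc_\ell(\theta_S)>\ell/100$. By Proposition~\ref{prop:hz} or
Lemma~\ref{lem:disc}(ii), $S$ has no multiple of $Q_2$ in
$[\rho_2\ell]$, for absolute $Q_2,\rho_2$. Lemma~\ref{lem:flat} applies
when $c$ is small.

Otherwise Lemma~\ref{lem:disc}(ii) gives $q\ll1/\epsilon$ with
$\|q\theta_S\|\ll1/(\epsilon\ell)$. Partition $[\ell]$ into
progressions of difference $q$ and length between $\eta^2\ell$ and
$3\eta^2\ell$. The phase varies by $o(1)$ on each. Those meeting $S$
therefore cover at most $0.52\ell$ integers, and $S$ has density at
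least $0.6$ on one of them.
\end{proof}

\subsection{Comparison with a given frequency}

\begin{lemma}\label{lem:inclusion}
Let $\xi$ be less than a small absolute constant, let $P\le n\le\ell$,
and suppose that $\Delta(S)\le\xi n$. If all but $\xi n$ elements
$m\le n$ of $S$ have $\|m\beta\|\ge1/3-\xi$, then
$\|\theta_S\pm\beta\|\ll\xi/n$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:relations}(b) to $(\theta_S,\beta)$.
Lemma~\ref{lem:disc}(i) excludes $k_2=0$. After a change of sign,
$\beta=\theta_S+t$ with $|t|\le C_0/n$. Put $n'=n/(10C_0)$. Consider
the $m\in Y\cap(n'/2,n']$ for which $m\theta_S$ lies in $I$, within
$|t|n'/4$ of the end towards which $t$ points. There are at least
$|t|n'^2/10-\Delta(S)$ of them, and at most $\Delta(S)$ lie outside
$S$. Each has $\|m\beta\|\le1/3-|t|n'/4$. So $|t|n'/4\le\xi$ or
$|t|n'^2\ll\xi n$.
\end{proof}

Say that $\beta$ \emph{governs} $S$ if all but $\delta\ell$ elements of
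$S$ have $\|m\beta\|\ge1/3-\delta$. Say that $\beta$ \emph{controls}
$S$ if a frequency within $1/(10\ell)$ of $\beta$ governs it. For small
$\delta$, Lemma~\ref{lem:inclusion} gives
\begin{equation}\label{eq:govern}
 \Delta(S)\le\delta\ell\text{ and $\beta$ governs $S$}
 \quad\Longrightarrow\quad\|\theta_S\pm\beta\|\le1/(100\ell).
\end{equation}
Put $\tilt(S,\beta)=\min(\ell,\ell^2\|\theta_S\pm\beta\|)$ if $S$ is
circular, and $\tilt(S,\beta)=\ell$ otherwise.

\begin{lemma}\label{lem:control}
If $\beta$ controls $S$, then
$\sigma(S)\ll\Psi_\ell(\beta)+\eta\tilt(S,\beta)$. If moreover
$\|\beta\|\le1/(10\ell)$, then $S$ is thin.
\end{lemma}

\begin{proof}
The second assertion follows from the definition. For the first, let
$\beta'$ be the governing frequency and assume $\sigma(S)>0$. If
$\disc_\ell(\beta')>\delta\ell$, then $\Psi_\ell(\beta)\gg\ell$ by
Lemma~\ref{lem:disc}(iii), and we are done. Otherwise $S$ differs from
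$\{m\le\ell:m\beta'\in I\}$ in $O(\delta\ell)$ places. For small
$\delta$ the latter set contains at least a quarter of the multiples of
$Q_0$ in $[\rho_0\ell]$, by Lemma~\ref{lem:disc}(ii) applied to
$Q_0\beta'$ and Lemma~\ref{lem:disc}(i). So $S$ contains such a
multiple and is circular by Proposition~\ref{prop:hz}.
Lemma~\ref{lem:relations}(b), applied to $(\beta',\theta_S)$, now gives
$\|\theta_S\pm\beta\|\ll1/\ell$. Lemmas~\ref{lem:stability}
and~\ref{lem:disc}(iii) finish the proof.
\end{proof}

The scales of the block are there for the following lemma. It shows
that an error in frequency either grows at the next scale or is paid
for linearly in the defect.

\begin{lemma}\label{lem:scales}
Let $S,S'$ be lines of lengths $\ell,\ell/2$ with $S\cup KS'$ sum-free
and $\Delta:=\Delta(S)+\Delta(S')\le\ell/K^3$. Then
$\|K\theta_S\pm\theta_{S'}\|\ll K^2\Delta/\ell^2$. If also
$\|\theta_S\pm\beta\|\ll1/\ell$, then
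\[
 K\|\theta_S\pm\beta\|\le\|\theta_{S'}\pm K\beta\|+O(K^2\Delta/\ell^2).
\]
\end{lemma}

\begin{proof}
Let $m\in S'$ have $Km\le\ell/2$ and $\|Km\theta_S\|=1/3-\xi$ with
$\xi>0$. For at least $\xi\ell/4-O(\Delta)$ integers $x\le\ell/2$, both
$x$ and $x+Km$ lie in $Y$ and have $\theta_S$-phase in $I$. One of the
two is missing from $S$, so $\xi\ll\Delta/\ell$. The first assertion
follows from Lemma~\ref{lem:inclusion} applied to $S'$, with
$n=\lfloor\ell/(2K)\rfloor$ and error parameter $O(K\Delta/\ell)$.
By Lemma~\ref{lem:disc}(i), $\|2K\theta_S\|\ge K^{4/3}/\ell$. Hence
$\|K\theta_S\pm K\beta\|=K\|\theta_S\pm\beta\|$, and the triangle
inequality gives the second assertion.
\end{proof}

\section{Structure of a bundle}\label{sec:bundle}

Fix a bundle, that is, lines $S_e$, $e\in E$, of length $\ell$ such
that $\bigcup_eeS_e$ is sum-free.

\subsection{The total surplus}

\begin{lemma}\label{lem:kill}
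Let $\epsilon\ge\eta$, and suppose that $Q^5$ lines at the node
$(k_1,\dots,k_t)$ have surplus at least $\epsilon\ell$. Then for some
$q\ll1/\epsilon$, every line at a descendant with $q\mid k_{t+1}$ is
thin.
\end{lemma}

\begin{proof}
Divide the elements $e$ at and below the node by $k_1\cdots k_t$, and
let $\mathcal S'$ be the union of the resulting sets $eS_e$. Cut
$[3P_t\ell/2]$ into cells of length $\lfloor\eta^3P_t\ell\rfloor$. By
Lemma~\ref{lem:dense}, for each of the given tags $p$ there are
$q\ll1/\epsilon$ and a set $F$, the intersection of a full cell with a
class modulo $q$, such that $\mathcal S'$ has density at least
$1/2+\rho/2$ in $F\cap p\Z$. There are at most $Q^4$ choices of
$(q,F)$, so $Q$ tags share one.

For two of these tags let $g_{p,p'}(r)$ be the density of
$\mathcal S'$ in $F\cap p\Z\cap(r+p'\Z)$. The large sieve \cite{sieve}
states that, for $\mathcal N\subseteq[N]$,
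\[
 \sum_{p'\le R}p'\sum_{r\bmod p'}
 \Big(|\mathcal N\cap(r+p'\Z)|-\frac{|\mathcal N|}{p'}\Big)^2
 \le(N+R^2)|\mathcal N| .
\]
The progression $F\cap p\Z$ has at least $P^3$ terms. So for each $p$
the variances of the functions $g_{p,p'}$ sum to $O(1)$. Hence there is
a pair for which both $g_{p,p'}$ and $g_{p',p}$ exceed $1/2+\rho/4$ at
all but a proportion $o(1)$ of the residues.

Let $e$ belong to one of the stated descendants. Then $q\mid e$,
$(e,pp')=1$ and $e\ll\eta^4P_t$. For all but $o(\ell)$ values
$m\le\ell$, both $g_{p,p'}(em)$ and $g_{p',p}(-em)$ exceed
$1/2+\rho/4$. Subtracting $em$ carries the first of the two underlying
progressions onto the second, apart from a proportion $o(1)$ at the
ends. So $em$ is a difference of two elements of $\mathcal S'$, and
$m\notin S_e$.
\end{proof}

\begin{proposition}\label{prop:surplus}
Every bundle satisfies
\[
 \sum_e\sigma(S_e)\ll\frac1h\sum_e\Delta(S_e)+\eta|E|\ell .
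\]
\end{proposition}

\begin{proof}
Let $\epsilon_\nu\ell$ be the $Q^5$-th largest surplus at a node $\nu$
of depth $t$. The total surplus there is at most
$(\epsilon_\nu+\eta)n_t\ell$. The nodes with $\epsilon_\nu<\eta$ or
$t>T-h$ contribute $O(\eta|E|\ell)$. At every other node,
Lemma~\ref{lem:kill} makes the whole subtrees of a proportion
$\gg\epsilon_\nu$ of the children thin. These subtrees contain
$\gg h\epsilon_\nu n_t$ lines, each of defect $\gg\ell$. Different
nodes give disjoint subtrees, because a thin subtree contains no node
with $\epsilon_\nu>0$.
\end{proof}

\subsection{One frequency for the bundle}
Call a line \emph{regular} if its defect is at most $\tau\ell$. Write
$\theta_p$ for the frequency of a regular line $S_p$ at the root. Say
that $\gamma$ \emph{controls the bundle} if $e\gamma$ controls $S_e$
for every $e\in E$.

\begin{proposition}\label{prop:frequency}
\leavevmode
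\begin{enumerate}
\item[(i)] If $100$ root lines are regular, there is $\gamma$ with
$\|\theta_p\pm p\gamma\|\ll1/\ell$ for all regular root lines.
\item[(ii)] If $100$ regular root lines have
$\|\theta_p\pm p\gamma\|\le1/(100\ell)$, then $\gamma$ controls the
bundle.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose in turn a small $\delta'$, a large $C_1$ and a small $\tau$.

\paragraph{Choosing three tags.}
At most one fraction with denominator at most $P^3$ lies within
$C_1/\ell$ of $\theta_p$, and at most three root tags divide its
denominator. Among the $100$ tags we can therefore choose three, none
of which divides the denominator attached to another. If $p$ is one of
them and $w$ is another, or the product of the other two, then
\begin{equation}\label{eq:nonresonant}
 \|kw\theta_p\|>C_1w/\ell\qquad(1\le k\le C_1).
\end{equation}
Otherwise the denominator would divide $k$, and
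Lemma~\ref{lem:disc}(i) would contradict regularity.

\paragraph{Counting triples.}
Let $p,p'$ be two of the three, let $e\in E\setminus\{p,p'\}$, and put
$n=\lfloor\ell/(10P)\rfloor$. For each $m\le\ell$ solve
$em=px_0+p'x_0'$ with $|x_0-em/(2p)|\le p'$, and set
\[
 x_j=x_0+jp',\qquad x_j'=x_0'-jp\qquad(j\in[n]).
\]
These numbers lie in $[-\ell,\ell]$. The value of $x_j$ determines $m$
modulo $p'$, so it arises from $O(n)$ pairs $(m,j)$. The same holds for
$x_j'$. If $m\in S_e$, then $|x_j|\notin S_p$ or $|x_j'|\notin S_{p'}$.
By regularity,
\begin{equation}\label{eq:cross}
 \#\{(m,j):m\in S_e,\ x_j\theta_p\in I,\ x_j'\theta_{p'}\in I\}
 \ll\tau\ell n .
\end{equation}

\paragraph{Finding the frequency.}
Take $e$ to be the third tag. Some $m$ then has $O(\tau n)$ indices $j$
in \eqref{eq:cross}. Lemma~\ref{lem:relations}(a) and
\eqref{eq:nonresonant} give
\[
 \|kp'\theta_p+k'p\theta_{p'}\|\ll P/\ell,\qquad kk'\ne0,\quad
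 |k|+|k'|\le3 .
\]
Suppose that $\{|k|,|k'|\}=\{1,2\}$ for all three pairs. Multiply each
relation by the remaining tag and eliminate two of the frequencies.
This gives $\|kp'p''\theta_p\|\ll P^2/\ell$ with $k$ of the form
$2^i\pm2^{3-i}\ne0$, contrary to \eqref{eq:nonresonant}. So some pair
has $|k|=|k'|=1$. Since $p,p'$ are coprime, after a change of sign
there is $\gamma$ with
\[
 \theta_p=p\gamma+\epsilon,\qquad\theta_{p'}=p'\gamma+\epsilon',
 \qquad|\epsilon|,|\epsilon'|\ll1/\ell .
\]
In case (ii) we instead use the given $\gamma$ and any pair, so that
$|\epsilon|,|\epsilon'|\le1/(100\ell)$.

\paragraph{Governing the other lines.}
Put $\gamma'=\gamma+\epsilon/(2p)+\epsilon'/(2p')$. For any
$e\ne p,p'$ and $j\le\delta'n$, the sum $x_j\theta_p+x_j'\theta_{p'}$
is within $\delta/4$ of $em\gamma'$. By \eqref{eq:nonresonant} and
Lemma~\ref{lem:disc}(ii), the phases $x_j\theta_p$ with
$j\le\delta'n$ have relative discrepancy at most $\delta/4$. So each
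$m\in S_e$ with $\|em\gamma'\|<1/3-\delta$ contributes
$\gg\delta\delta'n$ pairs to \eqref{eq:cross}. For small $\tau$ it
follows that $e\gamma'$ governs $S_e$. With \eqref{eq:govern} this
proves (i). In case (ii) we have $\|e\gamma'-e\gamma\|\le1/(10\ell)$,
and $S_p,S_{p'}$ are governed by their own frequencies. This proves
(ii).
\end{proof}

\section{Choosing the multipliers}\label{sec:multipliers}

Put $J_1=\lceil\lambda^3\rceil$, $J=J_1\lceil\lambda\rceil$,
$Q_1=\exp(\lambda^3)$ and $\Gamma=(y!)^{2J_1}$. Then
$\Gamma\ge Q_1^{10}$, and $\Gamma$ is divisible by each integer up to
$Q_1$ with no prime factor above $y$. Let
\[
 b=\lceil(2J+2)\log_2\Gamma\rceil,\qquad N_0=2^b,\qquad
 N_j=\Gamma^{2(J+1-j)}\quad(1\le j\le J).
\]
We have $y\le b\le y^2$, so $\eta b^{O(1)}=o(1)$. For $0\le j\le J$ put
\[
 R_j=\lceil L\exp(-j/J_1)+X\rceil,\qquad H=b^{17},\qquad M_j=HR_j .
\]

\subsection{A weight favoring large prime factors}
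Put $z=\lambda^{4/5}$. Let $\kappa$ be a random product of primes
$p\in(y,L^2]$, with independent exponents and
$\Prob(p^i\mid\kappa)=(z/p)^i$. Define
\[
 W(r)=\ind_{\{\Omega(r)\le\lambda^{5/6}\}}\sum_{k\mid r}k\,\Prob(\kappa=k).
\]
Since $k\,\Prob(\kappa=k)\le z^{\Omega(k)}$, we have $W\le\sqrt X$.
Only $k\le\exp(\lambda^2)$ contribute. In this subsection $r$ is
uniform on an interval of $N_j$ integers in $[3N_j]$. For any
$\varphi\ge0$,
\begin{equation}\label{eq:mixture}
 \E\,W(r)\varphi(r)\le2\sum_{k\le\exp(\lambda^2)}
 \Prob(\kappa=k)\,\E\big[\varphi(r)\bigm|k\text{ divides }r\big].
\end{equation}

Write $q_k=q/(q,k)$. Call $q$ \emph{admissible} if $q\le L^2$ and all
its prime factors exceed $y$. Then $\Omega(q)\le2\lambda^{3/4}$, and we
put $\zeta_q=z^{\Omega(q)}/q=\Prob(q\mid\kappa)$. For $q'\mid q$ we
have $\Prob(q_\kappa=q')\le\zeta_{q/q'}=\zeta_qq'z^{-\Omega(q')}$.
Hence
\begin{equation}\label{eq:divisors}
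 \frac1{\zeta_q}\,\E\,\frac{4^{\Omega(q_\kappa)}}{q_\kappa}
 \le\sum_{q'\mid q}(4/z)^{\Omega(q')}=1+O(\lambda^{-1/20}).
\end{equation}

\begin{lemma}\label{lem:rational}
If $q$ is admissible and $(a,q)=1$, then
\[
 \E\,W(r)\ind_{q\mid r}\asymp\zeta_q,\qquad
 \E\,W(r)\ind_{q\nmid r}\Psi_\ell(ar/q)
 \ll\lambda^{-1/20}\zeta_q\ell+X^{O(1)} .
\]
\end{lemma}

\begin{proof}
The first upper bound follows from \eqref{eq:mixture} and
\eqref{eq:divisors}. For the lower bound keep only the terms of $W$
with $q\mid k$. Given $q\mid\kappa$, the quotient $\kappa/q$ has the
law of $\kappa$, and $\E\,\Omega(\kappa)\ll z\log\lambda$. Given
$k\mid r$, the mean of $\Omega(r/k)$ is
$O(\log\log N_j)=O(\lambda^{1/4})$. By Markov's inequality the cutoff
in $W$ removes a proportion $o(1)$.

For the last bound take $i_0=\min(q_{sr},\lfloor\ell/s\rfloor)$ in
\eqref{eq:psi}. The terms with $i<i_0$ have $isar/q\ne0$ in $\T$. The
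mean of $\ind_{q\nmid isr}\|isar/q\|^{-1}$ is $O(\lambda)$, so these
terms contribute $X^{O(1)}$. Up to a further $X^{O(1)}$, what remains
of $\Psi_\ell$ is
\[
 \sum_s\frac{\ell\,(q_r,s)}{sq_r}\ll\frac{\ell\,2^{\Omega(q_r)}}{q_r}.
\]
The event $q_r=q'$ has weight $O(\zeta_{q/q'})$ by the first bound.
Summing over $q'>1$ and using \eqref{eq:divisors} gives the result.
\end{proof}

\begin{lemma}\label{lem:crude}
Let $\beta,\gamma\in\T$.
\begin{enumerate}
\item[(i)] If $\|q_0\gamma\|>Q_1/N_j$ for all $q_0\in[Q_1]$, then
$\E\,\Psi_\ell(r\gamma+\beta)\le X^{O(1)}$.
\item[(ii)] Let $\gamma$ be within $Q_1/N_j$ of a reduced fraction with
denominator $q_0\le Q_1$. For $q\mid q_0$ and $k\le\exp(\lambda^2)$,
\[
 \E\big[\Psi_\ell(r\gamma+\beta)\bigm|k\text{ divides }r\big]
 \ll\lambda\ell\,4^{\Omega(q_k)}/q_k+X^{O(1)} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\omega$ is within $1/q'^2$ of a reduced fraction with
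denominator $q'$. An arc of length $1/q'$ then contains $O(1)$ of any
$q'$ consecutive points $m\omega+\beta'$. So for $n\le L$ the mean of
$\min(n,1/(\eta\|m\omega+\beta'\|))$ over at least $q'$ consecutive
integers is $O(n/q'+\lambda/\eta)$. Take $i_0=\lfloor\ell/s\rfloor$ in
\eqref{eq:psi} and apply this to each term.

In (i), Dirichlet's theorem for $\omega=is\gamma$ gives $q'\le N_j$
with $\|q'is\gamma\|\le1/N_j$, and the hypothesis forces $q'>L$. In
(ii) we take $\omega=isk\gamma$ and
$q'=q_0/(q_0,isk)\ge q_k/((q_k,i)(q_k,s))$. It remains to use
$\sum_{i\le\ell}(q_k,i)/i\ll\lambda2^{\Omega(q_k)}$ and
$\sum_s(q_k,s)/s\ll2^{\Omega(q_k)}$.
\end{proof}

\subsection{The random construction}
There are three kinds of multipliers.

\paragraph{Main multipliers.}
For $1\le j\le J$ choose $R_j$ numbers $r\in(2N_j,3N_j]$ and $R_j$
numbers $r'\in[N_j]$, uniformly and independently. The integers
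$\Gamma^jr$ and $\Gamma^jr'$ are the \emph{sites} of level $j$. Join
each pair $\Gamma^jr,\Gamma^jr'$ independently with probability
$HW(r-r')/R_j\le1$. The differences $\Gamma^j(r-r')$ of joined sites
are the main multipliers of level $j$.

\paragraph{Targets.}
Fix a set $G\subseteq[2^{b-1}]$ of size $b^{10}$ such that, for every
$\gamma$ and every arc $U$, the condition $g\gamma\in U$ holds in the
same proportion on $G$ as on $[2^{b-1}]$, up to $1/\lambda$. These
conditions cut out only $2^{O(b)}$ subsets, since the cyclic order of
the phases changes only at fractions with denominator at most $2^b$.
So a random $G$ works by Hoeffding's inequality. The targets of level
$j$ are the sums $x+g$, with $x$ a site of level $j$ and $g\in G$. They
are less than $2^b$.

\paragraph{Tests.}
Index all targets by a cyclic group $\Z/R_*\Z$. Give each index
$\lceil\lambda^8\rceil$ independent uniform integers in $[0,2^b)$,
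called \emph{anchors}. Test $i$ uses the anchors of $i$ and of all
$i+2^k$ with $2^k<R_*$. Let $t$ be its target and $a_*$ one of its
anchors. The test is a graph with the following labelled vertices,
where $a$ runs over its anchors and $0\le k,k'\le b$:
\begin{alignat*}{2}
 &a,\quad a+2^k,\quad a+2^k+2^{k'}&\qquad&\text{with support }\{a\},\\
 &a-(a\bmod2^k)+(a_*\bmod2^k)&&\text{with support }\{a,a_*\},\ a\ne a_*,\\
 &a_*+(t\bmod2^k)&&\text{with support }\{a_*\}.
\end{alignat*}
Any two vertices are connected by a sequence of $O(b)$ vertices with
steps $0$ or $\pm2^k$. Join two vertices when their supports are
disjoint. The absolute differences along these edges are the
\emph{auxiliary multipliers}, and they have level $0$. Also join $a_*$
to $a_*+t$, an edge with multiplier $t$. A test has at most $b^5$
edges, so there are at most $M_0$ auxiliary edges in all.

Let $\D$ be the set of multipliers of the three kinds, and $\D_j$ the
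set of those of level $j$.

\begin{proposition}\label{prop:multipliers}
The choices can be made so that the following hold.
\begin{enumerate}
\item[(a)] The multipliers are nonzero, and the sets $dB$, $d\in\D$,
are disjoint. No main multiplier or target arises in a second way. Each
multiplier belongs to $O(\lambda)$ tests. Each site has $O(H)$
neighbors.
\item[(b)] For every $\gamma\in\T$ and every length $\ell$ there are a
level $j_0$, a number $\zeta\ge0$ and sets $Z_j$ of main multipliers of
level $j$, empty for $j\le j_0$, such that
\[
 \sum_{d\in\D_j\setminus Z_j}\Psi_\ell(d\gamma)\ll LX^{O(1)}
 +\zeta M_j\ell\cdot
 \begin{cases}0&j<j_0,\\ \lambda&j=j_0,\\ h^{-2}&j>j_0.\end{cases}
\]
For $j>j_0$ we have $\zeta M_j\ll|Z_j|+X^{O(1)}$, each site is an end of
$O(\zeta H+b)$ elements of $Z_j$, and $\|d\gamma\|\le1/(10L)$ for all
$d\in Z_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
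\emph{Coincidences.}
Consider an equation $md=\pm m'd'$ between two labelled multipliers,
with $m,m'\in B$ and with every potential main multiplier included. We
exempt it if $m=m'$ and either the labels agree or both are auxiliary
with a common anchor. If neither is auxiliary, the equation is
impossible or determines one site in terms of the others.

Suppose that $d$ is auxiliary. The at most four vertices involved leave
a window of at least $b/5$ binary digits which each of them copies from
a single anchor, before a shift independent of the anchors is added.
The two ends of an edge copy from different anchors. So the window
used by one end of $d$ has coefficient $\pm m$ or $\pm(m\pm m')$ in the
equation, and this is nonzero. Every nonexempt equation thus has
probability at most $\max(2^{-b/5},\Gamma^{-2})$. There are $L^{O(1)}$
of them, so with probability $1-o(1)$ none holds. Each anchor lies in
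$O(\lambda)$ tests. This gives (a) apart from the degree bound.

\paragraph{Concentration.}
By Chernoff's inequality, a sum of independent variables in $[0,u]$ is
within a factor two of its mean, up to an error $O(ut)$, with
probability at least $1-\exp(-t)$, for $t\ge1$. Fix a site and an
admissible $q$. The number of its edges with $q\mid r-r'$ has mean
$O(\zeta_qH)$ by Lemma~\ref{lem:rational}. Taking $t=b$, all these
numbers are $O(\zeta_qH+b)$. The case $q=1$ completes (a).

Now take $t=b^2$, which permits a union bound over $2^{O(b)}$ sums. For
a function $\varphi$ with values in $[0,1]$, first fix each $r$ and sum
$W(r-r')\varphi(r-r')$ over the random $r'$. Then condition on the
sites and sum over the random edges. The sum of $\varphi(r-r')$ over
the edges of level $j$ is thereby bounded above and below by constants
times the extreme values of $M_j\E\,W\varphi$ over the intervals in
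question, up to $X^{O(1)}$. We use this for the functions in
Lemma~\ref{lem:rational}, and for $\Psi_\ell(\Gamma^jr\gamma)$ with
$\gamma$ in a $2^{-3b}$-net, dividing $\Psi_\ell$ by $2\ell$.

The sum of $\Psi_\ell(d\gamma)$ over the targets of one level splits
into independent contributions of the sites. Given the sites, each test
shares anchors with $O(\lambda^2)$ others, so the tests fall into
$O(\lambda^2)$ independent families. The sums over targets and over
auxiliary edges are therefore at most twice their means plus
$LX^{O(1)}$. The upper bounds extend from the net to all $\gamma$ at
the cost of a constant factor.

\paragraph{Means.}
Let $j_0$ be the least $j$ for which $\|q_0\Gamma^j\gamma\|\le Q_1/N_j$
has a solution $q_0\in[Q_1]$. If there is none, put $j_0=J$ and
$\zeta=0$. Up to sign and an independent shift, a target or auxiliary
multiplier of level $j$ is $\Gamma^jr$, with $r$ uniform on $N_j$
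consecutive integers. So Lemma~\ref{lem:crude}(i) and $W\le X$ handle
every level without a solution.

Otherwise take $q_0$ least, and let $q$ be the part of $q_0$ composed
of primes above $y$. For $j>j_0$,
\[
 \Gamma^j\gamma=a_j/q+t_j,\qquad(a_j,q)=1,\qquad
 N_j|t_j|\le Q_1/\Gamma\le L^{-3}.
\]
Thus Lemma~\ref{lem:crude}(ii) applies at every level $j\ge j_0$. If
$q>L^2$, then $4^{\Omega(q)}/q\le q^{-1/2}\le1/L$. The case $k=1$ and
$W\le X$ then prove (b) with $\zeta=0$ and all $Z_j$ empty.

If $q\le L^2$, put $\zeta=\zeta_q$. For $j>j_0$ let $Z_j$ consist of
the main multipliers $\Gamma^j(r-r')$ with $q\mid r-r'$.
Lemma~\ref{lem:rational} gives the assertions about main multipliers at
these levels. At level $j_0$ use Lemma~\ref{lem:crude}(ii) with
\eqref{eq:mixture} and \eqref{eq:divisors}. Finally, a target or
auxiliary multiplier of level $j\ge j_0$ contributes
$O(\lambda\zeta\ell)+X^{O(1)}$ on average. This suffices, as level
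$j\ge1$ has only $2M_j/b^7$ targets.
\end{proof}

We fix such a choice. Then $|\D_j|\ll M_j$ and $L\le|\D|\le LX^{O(1)}$.

\section{Recovering a single rotation}\label{sec:tests}

Fix a sum-free set $\mathcal S\subseteq A_L$, and let $\Delta_*$ be the
total defect of its lines. Call a line \emph{precise} if its defect is
at most $\lambda^{-10}\ell$, and a bundle \emph{good} if its total
defect is at most $\lambda^{-20}|E|\ell$. In a good bundle all but a
proportion $\lambda^{-9}$ of the root lines are precise. A multiplier
$d$ is \emph{$v$-good} if $(d,0),\dots,(d,v)$ are good. A test is
$v$-good if all its multipliers are.

For distinct root tags $p,p'$ and $u\le P$ we have
\begin{equation}\label{eq:twotags}
 \|p\gamma\|,\|p'\gamma\|\le u/\ell
 \quad\Longrightarrow\quad\|\gamma\|\le u/(P\ell),
\end{equation}
because the fractions with denominators $p$ and $p'$ nearest to
$\gamma$ must coincide.

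\begin{lemma}\label{lem:value}
Each multiplier $d$ has a value $\vartheta(d)\in\T$ as follows. If $d$
is $v$-good, then each precise root line $S=S(d,v,p)$ satisfies
$\|\theta_S\pm K^vp\,\vartheta(d)\|\ll1/\ell_v$, and
\begin{equation}\label{eq:minor}
 \|kK^v\vartheta(d)\|\ge\lambda^2/(P\ell_v)\qquad(1\le k\le\lambda).
\end{equation}
\end{lemma}

\begin{proof}
For the scales $w$ at which $d$ is $w$-good, take $\gamma_w$ from
Proposition~\ref{prop:frequency}(i). By Lemma~\ref{lem:scales}, most
root tags have $\|pK\gamma_w\pm p\gamma_{w+1}\|\ll K/\ell_w$. Two of
them use the same sign. By \eqref{eq:twotags} we can choose the signs
of the $\gamma_w$ successively so that
$\gamma_{w+1}=K\gamma_w+\epsilon_w$ with
$|\epsilon_w|\ll K/(P\ell_w)$. Put
$\vartheta(d)=\gamma_0+\sum_wK^{-w-1}\epsilon_w$. Then
$K^v\vartheta(d)=\gamma_v+O(1/(P\ell_v))$. Inequality \eqref{eq:minor}
follows from Lemma~\ref{lem:disc}(i) applied to a precise line.
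\end{proof}

\subsection{One test}
Put $v_0=\lceil\log_2b\rceil$ and $\varpi_v=1/(K^vP\ell_v)$. In this
subsection we fix a $v$-good test with $v\ge v_0$, so that
$b^2\varpi_v\le\varpi_0$. Write $\vartheta(x,x')$ for the value of the
multiplier of an edge, and $\approx$ for equality up to $O(\varpi_v)$.
A \emph{short arc} at scale $w$ is an arc of length $1/(P\ell_w)$.

Let $\vartheta_1,\vartheta_2,\vartheta_3$ be the values on a triangle,
in any order, and let $w\le v$. The three multipliers form a Schur
triple. So for each root tag their three lines at scale $w$ have empty
intersection. Apply Lemma~\ref{lem:relations}(c) for the tags at which
all three lines are precise, and apply \eqref{eq:twotags} to two tags
with the same outcome. This gives a vector $k$ of the kind in
Lemma~\ref{lem:relations}(c) with
\begin{equation}\label{eq:triangle}
 \|K^w(k_1\vartheta_1+k_2\vartheta_2+k_3\vartheta_3)\|\ll1/(P\ell_w).
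\end{equation}
By \eqref{eq:minor} at most one $k_i$ vanishes. If one does, we call
the other two edges \emph{dependent}.

Suppose that at every scale all $|k_i|=1$. The signs at consecutive
scales then agree up to a common factor. Otherwise
$\|2K^{w+1}\vartheta_i\|\ll K/(P\ell_w)$ for some $i$, contrary to
\eqref{eq:minor}. Applying \eqref{eq:triangle} for $w=0,1,\dots,v$ in
turn, we obtain
\begin{equation}\label{eq:additive}
 \vartheta_1\pm\vartheta_2\pm\vartheta_3\approx0
\end{equation}
for some signs. Call a triangle with this property \emph{additive}.

\begin{lemma}\label{lem:spread}
For each vertex $x$ and each $w\le v$, a short arc contains
$K^w\vartheta(x,a)$ for only $O(1)$ anchors $a$. Consequently a given
edge is dependent on $xa$ for only $O(\lambda)$ anchors $a$.
\end{lemma}

\begin{proof}
For two such anchors apply \eqref{eq:triangle} to $xaa'$, with
$\vartheta_1=\vartheta(a,a')$. If $k_1=0$, then $|k|_1=3$, so $k_2+k_3$
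is odd, and this contradicts \eqref{eq:minor}. Hence
$K^w\vartheta(a,a')$ lies in one of $O(1)$ short arcs determined by the
given arc. With too many anchors, Ramsey's theorem would give a
triangle whose three scaled values lie in one short arc. Three precise
lines on it would have frequencies equal up to sign and
$O(1/\ell_w)$. They would share $\gg\ell_w$ elements, which is
impossible. For the last assertion, dependence at scale $w$ confines
$K^w\vartheta(x,a)$ to $O(1)$ short arcs, and there are $O(\lambda)$
scales.
\end{proof}

\begin{lemma}\label{lem:potential}
There is a function $\psi$ from the vertices to $\T$ with
$\vartheta(x,x')\approx\pm(\psi(x)-\psi(x'))$ on every edge.
\end{lemma}

\begin{proof}
\emph{A frame.}
By Lemma~\ref{lem:spread}, a random triangle of anchors fails to be
additive with probability $O(\lambda^{-7})$. So there is a set
$\mathcal F$ of $\lceil\lambda^2\rceil$ anchors all of whose triangles
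are additive. Fix $a_0,a_1\in\mathcal F$. Put $\phi_{a_0}=0$ and
$\phi_{a_1}=\vartheta(a_0,a_1)$. For the other $a\in\mathcal F$ choose
$\phi_a=\pm\vartheta(a_0,a)$ so that
$\vartheta(a_1,a)\approx\pm(\phi_a-\phi_{a_1})$. By
Lemma~\ref{lem:spread}, a condition $2\phi_a\approx\gamma$ holds for
$O(1)$ anchors.

The triangles $a_0aa'$ and $a_1aa'$ show that
\begin{equation}\label{eq:frame}
 \vartheta(a,a')\approx\pm(\phi_a-\phi_{a'}),
\end{equation}
unless $\phi_a+\phi_{a'}\approx\pm(\phi_a+\phi_{a'}-2\phi_{a_1})$. The
plus sign here contradicts \eqref{eq:minor}. The minus sign occurs for
$O(1)$ anchors $a'$ once $a$ is given.

\paragraph{Placing a vertex.}
Fix a vertex $x$. For all but $O(\lambda|\mathcal F|)$ pairs in
$\mathcal F$, the triangle $xaa'$ exists and is additive, and
\eqref{eq:frame} holds. For these pairs the two-point sets
$\{\phi_a\pm\vartheta(x,a)\}$ and
$\{\phi_{a'}\pm\vartheta(x,a')\}$ have approximately equal elements,
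and we say that they meet. One of the sets, say $\{u_1,u_2\}$, meets
all but $O(\lambda)$ others. Each set meeting it is approximately
$\{u_i,2\phi_a-u_i\}$ with $i=1$ or $2$, and we sort these sets into
two classes accordingly. By \eqref{eq:minor}, $u_1\not\approx u_2$.
Hence only $O(|\mathcal F|)$ pairs from different classes meet, and one
class has size $O(\lambda)$. Let $\psi(x)$ be the point $u_i$ of the
other class. Then
\begin{equation}\label{eq:star}
 \vartheta(x,a)\approx\pm(\psi(x)-\phi_a)
\end{equation}
for all but $O(\lambda)$ anchors $a\in\mathcal F$.

\paragraph{Checking an edge.}
Given an edge $xx'$, consider the triangles $xx'a$ for which
\eqref{eq:star} holds at both ends. Apply \eqref{eq:triangle} with
$\vartheta_1=\vartheta(x,x')$. By Lemma~\ref{lem:spread}, the cases
$k_2=0$ and $k_3=0$ occur for $O(\lambda)$ anchors. If $k_1=0$, then
substituting \eqref{eq:star} gives $\phi_a$ an odd coefficient. This
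confines $K^w\phi_a$ to $O(1)$ short arcs, so it too occurs for
$O(\lambda)$ anchors. The remaining triangles are additive. For each of
them $\vartheta(x,x')$ is approximately $\pm(\psi(x)-\psi(x'))$ or
$\pm(\psi(x)+\psi(x')-2\phi_a)$. The second alternative holds for only
$O(1)$ anchors.
\end{proof}

A point of the circle is determined by its distances to two points in
general position. We use this in the following form. If
$2(u_1-u_2)\not\approx0$, then
\begin{equation}\label{eq:twopoints}
 u-u_i\approx\pm(u'-u_i)\text{ for }i=1,2
 \quad\Longrightarrow\quad u\approx u'.
\end{equation}
Indeed, two minus signs would give $2u_1\approx u+u'\approx2u_2$. By
\eqref{eq:minor}, the values of $\psi$ at two anchors can serve as
$u_1,u_2$.

\begin{lemma}\label{lem:test}
There is $\theta\in\T$ such that
$\|\vartheta(d)\pm d\theta\|\ll b\varpi_v$ for every multiplier $d$ of
the test.
\end{lemma}

\begin{proof}
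Fix $k$. The edge between $a+2^k$ and $a'+2^k$ has the same multiplier
as $aa'$. So some isometry $\iota_k$ of $\T$ satisfies
$\psi(a+2^k)\approx\iota_k\psi(a)$ for two anchors, and then for all
anchors by \eqref{eq:twopoints}. Let $x,x'$ be any vertices with
$x'=x+2^k$. Using two anchors outside their supports, we obtain
$\psi(x')\approx\iota_k\psi(x)$ in the same way. Likewise $\psi$ is
approximately equal on vertices with the same numerical value.

The vertices $a+2^k+2^{k'}$ show that the $\iota_k$ approximately
commute. Suppose that one is a reflection $u\mapsto u_0-u$. Then each
of them preserves $2u-u_0$ up to sign and $O(\varpi_v)$. So
$2\psi-u_0$ is constant on the test up to sign and $O(b\varpi_v)$. Two
of any three anchors then have $\|2\vartheta(a,a')\|\ll b\varpi_v$,
contrary to \eqref{eq:minor} at scale $0$.

Hence $\iota_k$ is a rotation by some $\beta_k$, and
$\beta_{k+1}=2\beta_k+\epsilon_k$ with $|\epsilon_k|\ll\varpi_v$. Put
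$\theta=\beta_0+\sum_k2^{-k-1}\epsilon_k$, so that
$\beta_k\approx2^k\theta$. Summing over $O(b)$ steps gives
$\psi(x)-\psi(x')=(x-x')\theta+O(b\varpi_v)$.
\end{proof}

\subsection{Linking the tests}
Given $\theta$, call the bundle $(d,v)$ \emph{certified} if, for all
but a proportion $1/\lambda$ of the root tags $p$, the line
$S=S(d,v,p)$ is precise and
$\|\theta_S\pm K^vpd\theta\|\le1/(h\ell_v)$. By
Proposition~\ref{prop:frequency}(ii), a certified bundle is controlled
by $K^vd\theta$.

\begin{proposition}\label{prop:global}
There is $\theta\in\T$ for which the uncertified bundles $(d,v)$, with
$d$ a target or an auxiliary multiplier, satisfy
\[
 \sum|E|\ell_v\le b^7\Delta_*+LX^{O(1)} .
\]
\end{proposition}

\begin{proof}
Suppose that two tests whose indices differ by one of the steps $2^k$
are $v$-good, with frequencies $\theta,\theta'$ as in
Lemma~\ref{lem:test}. They share three anchors $a,a',a''$. In this
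paragraph $\approx$ has precision $O(b\varpi_v)$. After a change of
sign, $(a'-a'')\theta\approx(a'-a'')\theta'$. By \eqref{eq:twopoints},
$(x-a'')\theta\approx(x-a'')\theta'$ for $x=a$ and for every $x=a+2^k$.
So $2^k(\theta-\theta')\approx0$ for all $k\le b$, which gives
$\|\theta\pm\theta'\|\ll2^{-b}b\varpi_v$.

Choose an index $i_0$. Let $\theta$ be the frequency of test $i_0$ at
the largest $v\ge v_0$ for which it is $v$-good, or $0$ if there is no
such $v$. Join $i_0$ to each index $i$ by adding the binary digits of
$i-i_0$ one at a time. Let $v(i)$ be the largest $v\le V$ for which all
$O(\lambda)$ tests on this path are $v$-good, or $-1$ if there is none.
If $v(i)\ge v_0$, then every multiplier $d$ of test $i$ satisfies
$\|\vartheta(d)\pm d\theta\|\ll\lambda b\varpi_{v(i)}$, since
$d\ll2^b$.

Let $w\le v(i)-v_0$, and suppose that the root lines with tag $p$ are
precise at scales $w$ and $w+1$. By Lemmas~\ref{lem:value}
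and~\ref{lem:scales}, the line $S=S(d,w,p)$ has
$\|\theta_S\pm K^wp\,\vartheta(d)\|\ll1/(K\ell_w)$. Replacing
$\vartheta(d)$ by $d\theta$ costs
$O(\lambda b(2/K)^{v_0}/\ell_w)$. So $(d,w)$ is certified. Test $i$
therefore contributes $O(b^6|E|2^{-v(i)}L)$ to the sum in the
statement.

If $v(i)=V$, this is $X^{O(1)}$. Otherwise a test on the path has a
bundle at scale $v(i)+1$ that is not good. Then $|E|2^{-v(i)}L$ is at
most $2\lambda^{20}$ times the total defect of that test. For random
$i_0$ and fixed $i-i_0$, each test on the path is uniformly
distributed. The defects of all tests sum to $O(\lambda\Delta_*)$ by
Proposition~\ref{prop:multipliers}(a). So some $i_0$ gives a total of
$O(b^6\lambda^{22}\Delta_*)+LX^{O(1)}$.
\end{proof}

\subsection{The main multipliers}
Fix this $\theta$. A site $x$ is \emph{spoiled} at scale $v$ if more
than $|G|/\lambda$ of the bundles $(x+g,v)$ are uncertified. Let $U_v$
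be the set of these sites. Since $|G|=b^{10}$,
\begin{equation}\label{eq:spoiled}
 \sum_v|U_v|\,|E|\ell_v\le b^{-2}\Delta_*+LX^{O(1)} .
\end{equation}
Call a bundle \emph{weak} if fewer than half of its root lines are
regular. A weak bundle has total defect $\gg|E|\ell_v/h$.

\begin{lemma}\label{lem:edge}
Let $d=x-x'$ be a main multiplier with $x,x'\notin U_v$. Then $(d,v)$
is weak or is controlled by $K^vd\theta$.
\end{lemma}

\begin{proof}
Write $\ell=\ell_v$. By Markov's inequality, all but a proportion
$o(1)$ of the root tags $p$ have the following property, where
$\gamma=K^vp\theta$. For all but $o(|G|)$ shifts $g$, and for both
$t=x+g$ and $t=x'+g$, the line $S(t,v,p)$ is precise, with frequency
within $1/(h\ell)$ of $\pm t\gamma$. Such a line differs from
$\{m\le\ell:mt\gamma\in I\}$ in $o(\ell)$ places. Fix such a tag.

We claim that for all but $\delta\ell/2$ values $m\le\ell$, the phases
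$gm\gamma$, $g\in G$, have relative discrepancy at most $\delta/2$. If
not, the choice of $G$ and Lemma~\ref{lem:disc}(ii) give a bounded $q$
with $\|qm\gamma\|\ll2^{-b}$ for $\gg\ell$ values of $m$. Two of these
differ by $O(1)$, so $\|q'\gamma\|\ll2^{-b}$ for a bounded multiple
$q'$ of $q$. One of them has $m\gg\ell$, and
$m\|q'\gamma\|=\|q'm\gamma\|\ll2^{-b}$. Thus $\|q't\gamma\|\ll1/\ell$
for every target $t$. By Lemma~\ref{lem:disc}(i) this contradicts the
property of $p$.

Let $m\in S(d,v,p)$ be as in the claim, with $\|md\gamma\|<1/3-\delta$.
For at least $\delta|G|/2$ shifts, both $m(x+g)\gamma$ and
$m(x'+g)\gamma$ lie in $I$. Since $x+g=d+(x'+g)$, one of the two
corresponding lines omits $m$. The total number of such omissions is
$o(\ell|G|)$, so there are $o(\ell)$ such $m$. Hence $d\gamma$ governs
$S(d,v,p)$. If the bundle is not weak, \eqref{eq:govern} and
Proposition~\ref{prop:frequency}(ii) complete the proof.
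\end{proof}

\section{Proof of the product-set estimate}\label{sec:proof}

Let $\sigma_*$ be the total surplus of the lines of $\mathcal S$. Since
\[
 |\mathcal S|-|A_L|/3\le\sigma_*-c\Delta_*,
\]
it is enough to prove that $\sigma_*\le o(\Delta_*)+LX^{O(1)}$.

\paragraph{Rejected bundles.}
For each scale $v$ let $j_v\ge1$ be the first level $j$ with more than
$R_j/\lambda$ spoiled sites, or $J+1$ if there is none. \emph{Accept}
the bundle $(d,v)$ if the level of $d$ is less than $j_v-J_1$ and
$K^vd\theta$ controls the bundle. Reject it otherwise.

The levels from $j_v-J_1$ onwards contain
$O(HJ_1\lambda|U_v|)+X^{O(1)}$ multipliers. Any other rejected bundle
is counted in Proposition~\ref{prop:global}, or is weak, or belongs to
one of the $O(H|U_v|)$ main multipliers with a spoiled end. By
\eqref{eq:spoiled},
\begin{equation}\label{eq:rejected}
 \sum_{(d,v)\text{ rejected}}|E|\ell_v\le b^{O(1)}\Delta_*+LX^{O(1)} .
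\end{equation}
As $\eta b^{O(1)}=o(1)$, Proposition~\ref{prop:surplus} bounds the
surplus of the rejected bundles by $o(\Delta_*)+LX^{O(1)}$.

By Lemma~\ref{lem:control}, a line $S=S(d,v,e)$ in an accepted bundle
has
\begin{equation}\label{eq:accepted}
 \sigma(S)\ll\Psi_{\ell_v}(K^ved\theta)+\eta\tilt(S,K^ved\theta).
\end{equation}

\paragraph{Tilts.}
Fix $d$ and $e$, and let $t_v$ and $\Delta_v$ be the tilt and defect at
scale $v$. If scales $v$ and $v+1$ are both accepted, then
\[
 t_v\le t_{v+1}/2+K^3(\Delta_v+\Delta_{v+1}).
\]
This is trivial if $\Delta_v+\Delta_{v+1}>\ell_v/K^3$, and otherwise it
follows from \eqref{eq:govern} and Lemma~\ref{lem:scales}. If scale
$v+1$ is rejected, or $v=V$, we use $t_v\le\ell_v$. By
\eqref{eq:rejected} the tilts of all accepted lines sum to at most
$b^{O(1)}\Delta_*+LX^{O(1)}$. Their contribution to
\eqref{eq:accepted} is $o(\Delta_*)+LX^{O(1)}$.

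\paragraph{Discrepancies.}
Fix $v$ and $e$, apply Proposition~\ref{prop:multipliers}(b) to
$\gamma=K^ve\theta$ and $\ell=\ell_v$, and put
\[
 \Pi(v,e)=\zeta\ell_v\sum_{j_0<j<j_v}M_j .
\]
An accepted line with $d\in Z_j$ is thin by Lemma~\ref{lem:control}, so
it has no surplus. For the other accepted lines, the first terms in
\eqref{eq:accepted} sum to
\begin{equation}\label{eq:gain}
 O(h^{-2}\Pi(v,e))+LX^{O(1)} .
\end{equation}
This includes level $j_0$. That level matters only if $j_0<j_v-J_1$,
and then $\Pi(v,e)\gg\lambda^3\zeta\ell_vM_{j_0}$.

For $j<j_v$, at most $R_j/\lambda$ sites of level $j$ are spoiled. So
the number of elements of $\bigcup_{j_0<j<j_v}Z_j$ with no spoiled end
is at least a constant times $\Pi(v,e)/\ell_v$, less
$O(b|U_v|)+X^{O(1)}$. For each such $d$, Lemmas~\ref{lem:edge}
and~\ref{lem:control} show that $(d,v)$ is weak or $S(d,v,e)$ is thin.
The lengths of all thin lines and of all lines in weak bundles sum to
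$O(h\Delta_*)$. With \eqref{eq:spoiled} we obtain
\[
 \sum_{v,e}\Pi(v,e)\ll h\Delta_*+LX^{O(1)} .
\]
The sum of \eqref{eq:gain} over $v$ and $e$ is therefore
$O(\Delta_*/h)+LX^{O(1)}$. Proposition~\ref{prop:main} follows, and
with it Theorem~\ref{thm:main}.

\appendix
\section{A progression of density above one half}\label{app:flat}

The limit group and the weighted use of Kneser's inequality below are
taken from the proof of \cite[Proposition~4.1]{hz}. A similar weight
appears in \cite[Section~4.1]{zhang}, and \cite[Theorem~4.1]{egm} gives
a dense progression when the density is strictly above $1/3$.

\begin{proof}[Proof of Lemma~\ref{lem:flat}]
Take counterexamples with $\rho\to0$. Let $M$ be the least multiple of
$Q_2$ that is at least $4n$. Then $S^\pm=S\cup(-S)$ is sum-free in
$\Z/M\Z$. List the frequencies $r_1,r_2,\dots$ by decreasing modulus of
the normalized Fourier coefficient of $\ind_{S^\pm}$, padding the list
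with zeros, and put
\[
 \pi(m)=(m/M,\ m/Q_2,\ r_1m/M,\ r_2m/M,\ \dots)\in\T^{\mathbb N}.
\]
Along a subsequence, the images of the uniform measure converge to the
Haar measure of a closed subgroup $\mathcal G$, since their Fourier
coefficients are zero or one. The images of its restriction to $S^\pm$
converge to a measure with an even density
$\varphi:\mathcal G\to[0,1]$. Distinct characters of $\mathcal G$
eventually pull back to distinct frequencies. The cubes of the Fourier
coefficients of $\ind_{S^\pm}$ sum to zero, and by Parseval those after
the first $k$ have total modulus at most $k^{-1/2}$. Hence
\[
 \iint\varphi(x)\varphi(x')\varphi(x+x')\,dx\,dx'=0 .
\]

Let $t:\mathcal G\to\T$ be the first coordinate, let $\mathcal G_0$ be
the identity component of its kernel, and let $D(x)$ be the mean of
$\varphi$ on $x+\mathcal G_0$. A character trivial on $\mathcal G_0$
has a positive multiple in $\Z t$. It therefore pulls back to a
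frequency within $O(1/n)$ of a rational with bounded denominator. So
the squared modulus of a trigonometric polynomial on
$\mathcal G/\mathcal G_0$ pulls back to a function that is nearly
constant on progressions of a fixed difference and of length
$\epsilon n$, for small fixed $\epsilon$. On these $S$ has density at
most $1/2+o(1)$. Thus $D\le1/2$ almost everywhere.

The function $D$ vanishes outside $\mathcal U=\{x:\|t(x)\|\le1/4\}$,
and its mean on $\mathcal U$ is at least $1/3$. It also vanishes almost
everywhere on the neighborhood of zero where $\|t(x)\|<\rho_2/5$ and
the second coordinate is zero.

Kneser's inequality \cite[Corollary~1.2]{tao} states that, for sets
$U_1,U_2$ of positive measure in a compact connected abelian group,
$\ind_{U_1}*\ind_{U_2}$ is positive on a set of measure at least
$\min(1,|U_1|+|U_2|)$. Apply it to the supports of $\varphi$ on cosets
of $\mathcal G_0$. For almost all $x,x'$ we obtain
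\begin{equation}\label{eq:kneser}
 D(x)+D(x')+D(x+x')\le1 ,
\end{equation}
using $D\le1/2$ when one of the three terms is zero.

Average \eqref{eq:kneser} over $x,x',x+x'\in\mathcal U$ with the weight
$\|t(x)\|+\|t(x')\|+\|t(x+x')\|$. For fixed $x$ with $\|t(x)\|=s$, the
weight integrates to $s(1/2-s)+1/16+(1/4-s)^2=1/8$. By symmetry all
three marginals are uniform on $\mathcal U$, so the left side of
\eqref{eq:kneser} has average at least one. But it vanishes on a set of
positive weight near the origin, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bedert}
B.~Bedert, \emph{Large sum-free subsets of sets of integers via
$L^1$-estimates for trigonometric series}, arXiv:2502.08624.

\bibitem{bloom}
T.~F. Bloom, \emph{Erd\H{o}s Problem \#792},
\url{https://www.erdosproblems.com/792}.

\bibitem{blr}
M.~Blum, M.~Luby and R.~Rubinfeld, \emph{Self-testing/correcting with
applications to numerical problems}, J. Comput. System Sci.
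\textbf{47} (1993), 549--595.

\bibitem{eberhard}
S.~Eberhard, \emph{F{\o}lner sequences and sum-free sets},
Bull. Lond. Math. Soc. \textbf{47} (2015), 21--28.

\bibitem{egm}
S.~Eberhard, B.~Green and F.~Manners, \emph{Sets of integers with no
large sum-free subset}, Ann. of Math. (2) \textbf{180} (2014),
621--652.

\bibitem{erdos}
P.~Erd\H{o}s, \emph{Extremal problems in number theory}, Proc. Sympos.
Pure Math., vol.~VIII, Amer. Math. Soc., 1965, 181--189.

\bibitem{hz}
D.~Han and Q.~Zhong, \emph{Power bounds for sum-free subsets of sets of
integers}, arXiv:2612.43673.

\bibitem{sieve}
H.~L. Montgomery, \emph{The analytic principle of the large sieve},
Bull. Amer. Math. Soc. \textbf{84} (1978), 547--567.

\bibitem{ten}
H.~L. Montgomery, \emph{Ten lectures on the interface between analytic
number theory and harmonic analysis}, CBMS Regional Conference Series
in Mathematics, vol.~84, Amer. Math. Soc., 1994.

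\bibitem{tao}
T.~Tao, \emph{An inverse theorem for an inequality of Kneser},
arXiv:1711.04337.

\bibitem{zhang}
X.~Zhang, \emph{A logarithmic saving in the sum-free subset problem},
arXiv:2611.31828.

\end{thebibliography}

\end{document}
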